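\documentclass[12pt,english]{smfart}

\usepackage{smfthm}
\usepackage{amssymb}

\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gal}{\mathcal{G}_{\Qp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\dpar}[1]{(\!( #1 )\!)}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}
\newcommand{\smat}[1]{\left( \begin{smallmatrix} #1 \end{smallmatrix} \right)}


\title[Locally compact representations of $\GL_2(\Qp)$]{Locally compact representations of $\GL_2(\Qp)$ and Galois representations of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{11F; 11S; 20C; 22D; 22E}

\keywords{Modular representation; locally compact module; Galois representation; $(\phi,\Gamma)$-module; $p$-adic Langlands correspondence; complementary series}

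\begin{document}

\begin{abstract}
We classify the irreducible representations of $\GL_2(\Qp)$, with a central character, on locally compact vector spaces over a finite field of characteristic $p$. Besides the smooth representations and their duals, there are two families. The first consists of Colmez's representations $D \boxtimes \PP$ attached to irreducible Galois representations of arbitrary dimension. The second is a non-admissible complementary series, which we determine up to a change of topology.

We also prove that Colmez's construction identifies the category of all mod $p^r$ representations of the absolute Galois group of $\Qp$ with the category of admissible locally compact representations $V$ of $\GL_2(\Qp)$, with a fixed central character, such that neither $V$ nor its dual has a non-zero smooth vector.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

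The $p$-adic local Langlands correspondence for $\GL_2(\Qp)$ concerns Galois representations of dimension $2$, but most of Colmez's constructions make sense in any dimension, and one would like to know what they produce. For the Borel subgroup, the answer was found by Berger and Vienney \cite{BV}: its infinite dimensional smooth irreducible mod $p$ representations with a given central character correspond to the irreducible representations of $\gal=\mathrm{Gal}(\overline{\mathbf{Q}}_p/\Qp)$ of all dimensions. For $\GL_2(\Qp)$ itself, absolutely irreducible smooth representations only account for dimensions at most $2$ (see \cite{BL} and \cite{Br}). The same is true of admissible unitary Banach representations (see \cite{Pa} and \cite{CDP}), and the categorical correspondence of \cite{DEG} is also a statement about rank $2$. In this article, we show that all Galois representations appear in the representation theory of $\GL_2(\Qp)$ once discrete spaces are replaced by locally compact ones, and we determine what else appears.

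Let $\OO$ be the ring of integers of a finite extension of $\Qp$, with uniformizer $\varpi$ and residue field $E$, and let $\delta : \Qp^\times \to \OO^\times$ be a continuous character. If $\rho$ is a representation of $\gal$ on a finite $\OO$-module, with $(\phi,\Gamma)$-module $D(\rho)$, then Colmez defines a representation $\Sigma_\delta(\rho) = D(\rho) \boxtimes_\delta \PP$ of $\GL_2(\Qp)$. It is locally compact, but it is neither discrete nor compact if $\rho \neq 0$. We say that a locally compact representation $V$ is \emph{irreducible} if it has no non-trivial closed stable submodule. It is \emph{admissible} if the compact open $\GL_2(\Zp)$-stable submodules of $V$ and of its Pontryagin dual are finitely generated over $\OO\dcroc{\GL_2(\Zp)}$. A \emph{contracting character} is a continuous character $\chi$ of $\Qp^\times$ with values in a local field $E_\chi \supset E$, such that $|\chi(p)|<1$ and such that the values of $\chi$ span a dense $E$-subspace of $E_\chi$. It gives rise to a continuous principal series $I_\delta(\chi)$, see \S \ref{constr}.

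\begin{enonce*}{Theorem A}
If $V$ is an infinite irreducible locally compact $E$-linear representation of $\GL_2(\Qp)$ with central character $\delta$, then exactly one of the following holds.
\begin{enumerate}
\item $V$ is discrete, and hence a smooth irreducible representation.
\item $V$ is compact, and hence the dual of a smooth irreducible representation.
\item $V \simeq \Sigma_\delta(\rho)$ for an irreducible $E$-linear representation $\rho$ of $\gal$, which is unique up to isomorphism.
\item $V$ injects continuously in $I_\delta(\chi)$ for a contracting character $\chi$, which is unique up to isomorphism.
\end{enumerate}
The representation $V$ is admissible in cases (1), (2) and (3), and not in case (4). Every contracting character occurs in case (4), and two representations with the same $\chi$ contain a common dense $E[\GL_2(\Qp)]$-submodule.
\end{enonce*}

No finiteness assumption is made on $V$. We call the representations of type (4) the \emph{complementary series}; we do not try to list the topologies that are possible for a given $\chi$. The next result says which $\rho$ occur in case (3). Here $\omega$ is the mod $p$ cyclotomic character.

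\begin{enonce*}{Theorem A'}
If $\rho$ is an absolutely irreducible $E$-linear representation of $\gal$, then $\Sigma_\delta(\rho)$ is reducible if and only if either $\dim \rho=1$, or $\dim \rho=2$ and $\det \rho = \delta\omega$.
\end{enonce*}

The smooth correspondence therefore sits at the reducibility points of a family indexed by all irreducible Galois representations, much as the discrete series of $\GL_2(\mathbf{R})$ sits at the reducibility points of the principal series. Our last result upgrades this to an equivalence of categories. As in the previous theorems, there is no restriction on $p$ and no genericity assumption.

\begin{enonce*}{Theorem B}
For every $r \geq 1$, the functor $\rho \mapsto \Sigma_\delta(\rho)$ is an equivalence between
\begin{enumerate}
\item the category of continuous representations of $\gal$ on finite $\OO/\varpi^r$-modules;
\item the category of admissible locally compact $\OO/\varpi^r$-linear representations $V$ of $\GL_2(\Qp)$ with central character $\delta$, such that neither $V$ nor its dual contains a non-zero smooth vector.
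\end{enumerate}
\end{enonce*}

Along the way, we describe the closed subrepresentations of any $\Sigma_\delta(\rho)$ (corollary \ref{subreps}).

To prove these theorems, we have to extract a $(\phi,\Gamma)$-module from a representation that may have neither smooth vectors nor a stable compact open submodule, so that weights and Hecke operators are not available. We show that, unless the representation maps to some $I_\delta(\chi)$, it has a subquotient for the mirabolic subgroup that is smooth and finitely generated, with no Jacquet module. To this subquotient we apply the method of \S IV of \cite{Cgl}, \cite{Em} and \S 5 of \cite{BV}. We return to $\GL_2(\Qp)$ by means of a Frobenius reciprocity for $D \boxtimes_\delta \PP$ (theorem \ref{frob}). For duals of smooth representations of finite length, this last step is essentially due to Colmez (\S IV.4 of \cite{Cgl}, see also \S III of \cite{CD}).

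Note that the absence of a stable compact open submodule in theorem A' follows from the known smooth theory; the new point is that there is no other kind of subrepresentation. Our construction of the complementary series is a characteristic $p$ relative of the spaces of $\mathcal{C}^r$ functions used in \cite{BB}.

\subsection*{Notation}
We fix $r \geq 1$ and let $A=\OO/\varpi^r$. Let $G=\GL_2(\Qp)$, with center $Z$, and let $K=\GL_2(\Zp)$ and $G'=\SL_2(\Qp)$. We write
\[ u(b)=\smat{1&b\\0&1}, \quad u^-(c)=\smat{1&0\\c&1}, \quad [a]=\smat{a&0\\0&1}, \quad t=[p], \quad w=\smat{0&1\\1&0}. \]
Let $N=u(\Qp)$, $N_m=u(p^m\Zp)$, $N_m^-=u^-(p^m\Zp)$ and $\Gamma=[\Zp^\times]$. Let $P=N \cdot [\Qp^\times]$ be the mirabolic subgroup, so that $G=PZK$, and let $P_0=N_0\Gamma$ and $P^+=\cup_{n \geq 0} P_0t^n$. The completed group algebra of $N_0$ is $A\dcroc{X}$ with $X=u(1)-1$, and $tX=\phi(X)t$ with $\phi(X)=(1+X)^p-1$. If $N$ acts on $V$, then $V(N)=\sum_{u \in N}(u-1)V$. Class field theory is normalized as in \cite{CDP}.

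\section{Locally compact representations}\label{lcreps}

In this section, we set up the category in which we work, and prove a contraction property that is used throughout.

From now on, a \emph{representation} of $G$, $P$ or $P^+$ is a locally compact Hausdorff $A$-module with a jointly continuous linear action. Maps are continuous and subrepresentations are closed. Representations of $G$ have central character $\delta$, and their duals have central character $\delta^{-1}$. Since $\delta$ is arbitrary, our results apply to both.

A \emph{lattice} in $V$ is a compact open submodule. Being killed by $p^r$, the group $V$ is totally disconnected, so the lattices form a basis of neighborhoods of $0$. If $H$ is a compact group acting on $V$, then so do the $H$-stable lattices, and every compact subset of $V$ is contained in one of them. In particular $A\dcroc{H}$ acts on $V$, and $X^n \to 0$ uniformly on compact subsets of $V$.

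Let $V^*$ be the module of continuous linear maps $V \to A$, with the compact-open topology. This is the Pontryagin dual of $V$. Duality exchanges subrepresentations and quotients, and it exchanges discrete and compact representations. The orthogonal $\Lambda^\perp$ of a lattice $\Lambda$ is a lattice.

\begin{defi}
A representation $V$ of $G$ is \emph{compactly generated} if some lattice generates it as an $A[G]$-module. It is \emph{admissible} if the $K$-stable lattices of $V$ and of $V^*$ are finitely generated over $A\dcroc{K}$.
\end{defi}

By duality, $V^*$ is compactly generated if and only if some lattice of $V$ contains no non-zero subrepresentation. The ring $A\dcroc{K}$ is noetherian by \cite{La}, so admissibility can be checked on one lattice of $V$ and one of $V^*$, and it passes to subquotients. For discrete $V$, it is the usual notion.

Note that $N$ and $G'$ have no non-trivial finite quotient. If $G'$ acts trivially on $V$, then $G$ acts through a finite quotient, so that $V$ is finite as soon as it is admissible or irreducible.

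\begin{lemm}\label{contract}
Let $V$ be a representation of $P^+$ and let $\Lambda$ be an $N_0$-stable lattice.
\begin{enumerate}
\item If $b \gg 0$, then $t^nX^b\Lambda \subset X^{b+n}\Lambda$ for all $n \geq 0$.
\item If $m \gg 0$, then $t^n(u-1)\Lambda \subset X^n\Lambda$ for all $u \in N_m$ and $n \geq 0$.
\item If $V$ is a representation of $G$, if $\Lambda$ is $K$-stable and if $m \gg 0$, then $t^{-n}(u-1)v \to 0$ as $n \to +\infty$, uniformly for $u \in N_m^-$ and $v \in \Lambda$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose $a$ such that $X^at\Lambda \subset \Lambda$. Since $\phi(X) \equiv X^p \bmod p$ and $p^r=0$ in $A$, we have $\phi(X)^b \in X^{pb-pr}A\dcroc{X}$ for $b \geq r$. Hence $tX^b\Lambda=\phi(X)^bt\Lambda \subset X^{pb-pr-a}\Lambda \subset X^{b+1}\Lambda$ for $b \gg 0$, which gives (1). Item (2) follows because $\phi^m(X) \in X^bA\dcroc{X}$ for $m \gg 0$. Item (3) is obtained by conjugating (2) by $w$.
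\end{proof}

\section{Colmez's construction}\label{colmez}

In this section, we state the results from the literature that we need, and derive the first properties of $D \boxtimes_\delta \PP$.

A \emph{$(\phi,\Gamma)$-module} is a finitely generated $A\dpar{X}$-module $D$ with commuting continuous semilinear actions of $\phi$ and $\Gamma$, such that every $x \in D$ can be written uniquely as $\sum_{i=0}^{p-1}(1+X)^i\phi(x_i)$. We put $\psi(x)=x_0$, so that for all $n \geq 0$,
\begin{equation}\label{expand}
x=\sum_{b=0}^{p^n-1}(1+X)^b\phi^n\psi^n((1+X)^{-b}x).
\end{equation}
We view $D$ as a representation of $P^+$, with $t$ acting by $\phi$. Fontaine's functor $\rho \mapsto D(\rho)$ is an equivalence between representations of $\gal$ on finite $A$-modules and $(\phi,\Gamma)$-modules (see \cite{Fo}).

\begin{lemm}\label{vanish}
There is an $N_0$-stable lattice $M$ of $D$ such that $\phi^n(M) \subset X^nM$ for all $n \geq 0$. If $x \in D$, and if $\psi^n((1+X)^{-b}x) \in M$ for all $b \in \Zp$ once $n$ is large enough, then $x=0$.
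\end{lemm}

\begin{proof}
The lattice $M$ is given by lemma \ref{contract}, and \eqref{expand} shows that $x \in X^nM$ for $n \gg 0$.
\end{proof}

The following is proved in \S II.1 of \cite{Cgl} (see also \S III of \cite{CD}).

\begin{theo}\label{sheaf}
To each $(\phi,\Gamma)$-module $D$ is attached functorially a representation $\Sigma_\delta(D)=D \boxtimes_\delta \PP$ of $G$ with central character $\delta$, with the following properties.
\begin{enumerate}
\item It carries continuous projectors $\Res_U$ indexed by the compact open subsets $U$ of $\PP(\Qp)$. They are additive in $U$, and satisfy $\Res_{\PP}=\mathrm{Id}$, $\Res_U\Res_{U'}=\Res_{U \cap U'}$ and $g\Res_Ug^{-1}=\Res_{gU}$.
\item The image of $\Res_{\Zp}$ is $D$, as a representation of $P^+$.
\item We have $\Sigma_\delta(D)^*=\Sigma_{\delta^{-1}}(\check{D})$ functorially, where $\check{D}$ is the Cartier dual of $D$.
\end{enumerate}
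\end{theo}

We usually write $\Sigma(D)$ for $\Sigma_\delta(D)$. Since $\PP(\Qp)=\Zp \sqcup w(p\Zp)$, we have $\Sigma(D)=D \oplus w\phi(D)$. The functor $\Sigma$ is therefore exact, and takes injections to closed embeddings and surjections to open maps. We also have $\Res_{\Zp}(t^{-1}z)=\psi(\Res_{\Zp}z)$.

\begin{lemm}\label{basic}
The representation $\Sigma(D)$ is admissible and compactly generated, and has no non-zero smooth vector. The module $\Sigma(D)^N$ is finite, and it is the set of $z$ such that $\Res_{\Zp}(t^nz)=0$ for all $n \geq 0$.
\end{lemm}

\begin{proof}
Let $M$ be as in lemma \ref{vanish}. It is finitely generated over $A\dcroc{X}$, so $A\dcroc{K} \cdot M$ is a lattice that is finitely generated over $A\dcroc{K}$. A lattice whose image under $\Res_{\Zp}$ lies in $M$ contains no non-zero subrepresentation, by lemma \ref{vanish}. These two facts, applied to $D$ and $\check{D}$, show that $\Sigma(D)$ is admissible and compactly generated.

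If $z$ is fixed by $N_m$ with $m \geq 0$, then $\phi^m(X)\Res_{\Zp}z=0$ and so $\Res_{\Zp}z=0$. This shows that smooth vectors are zero, and that $\Sigma(D)^N$ is contained in the set $S$ of $z$ such that $\Res_{\Zp}(t^nz)=0$ for all $n \geq 0$. The set $S$ consists of the sections supported at $\infty$, so it is stable under $N$ and $wS=\cap_n\phi^n(D)$. This last module is finite (see \S II.2 of \cite{Cmir}), and hence $N$ acts trivially on $S$.
\end{proof}

We end with the smooth mod $p$ correspondence, which is not used in the proof of theorem B. If $\rho$ is absolutely irreducible over $E$, we say that $(\rho,\delta)$ is \emph{compatible} if either $\dim\rho=1$, or $\dim\rho=2$ and $\det\rho=\delta\omega$.

\begin{theo}\label{known}
Assume that $A=E$.
\begin{enumerate}
\item Every smooth irreducible representation of $G$ with a central character is admissible.
\item If $(\rho,\delta)$ is compatible, then $\Sigma_\delta(\rho)$ has a $G$-stable lattice.
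\item If $\pi$ is smooth, absolutely irreducible and infinite dimensional, with central character $\delta^{-1}$, then after a finite extension of $E$, the dual $\pi^*$ is isomorphic to a $G$-stable lattice of $\Sigma_\delta(\rho)$ for some compatible pair $(\rho,\delta)$.
\end{enumerate}
\end{theo}

\begin{proof}
Item (1) is part of the classification of \cite{BL} and \cite{Br}. Items (2) and (3) combine this classification with theorems 0.10, II.3.1 and IV.4.7 of \cite{Cgl}; see also \S III of \cite{CD}. Dimension $1$ corresponds to the principal and special series, and dimension $2$ to the supersingular representations.
\end{proof}

\section{Frobenius reciprocity}\label{recip}

In this section, we show that a map to $\Sigma(D)$ is determined by data that involve only the mirabolic subgroup.

\begin{defi}
Let $V$ be a representation of $P$ and let $D$ be a $(\phi,\Gamma)$-module. A \emph{$\psi$-map} is a continuous $A$-linear and $P_0$-equivariant map $\beta : V \to D$ such that $\beta(t^{-1}v)=\psi(\beta(v))$ for all $v \in V$.
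\end{defi}

\begin{lemm}\label{extend}
Let $V' \subset V$ be representations of $P$ such that each lattice of $V$ is sent into $V'$ by a power of $X$. Every $\psi$-map $\beta : V' \to D$ then extends to a $\psi$-map on $V$.
\end{lemm}

\begin{proof}
Put $\beta(v)=X^{-b}\beta(X^bv)$ for $b \gg 0$. This map is continuous and $P_0$-equivariant, and for $b \gg 0$ we have $X^b\beta(t^{-1}v)=\beta(t^{-1}\phi(X)^bv)=\psi(\phi(X)^b\beta(v))=X^b\psi(\beta(v))$.
\end{proof}

\begin{prop}\label{kernel}
If $V$ is a representation of $G$ and $\beta : V \to D$ is a $\psi$-map, then $\ker\beta$ is stable under $N_1^-$.
\end{prop}

\begin{proof}
The module $V_0=\ker\beta$ is stable under $Z$, $P_0$ and $t^{-1}$. If $b \in \Zp$ and $c \in p\Zp$, then $u(-b)u^-(c)=hu^-(c')u(-b')$, where $h=\mathrm{diag}(1-bc,(1-bc)^{-1})$, $c'=c(1-bc)$ and $b'=b/(1-bc)$. Writing $v'=u(-b')v$, we get
\begin{equation}\label{local}
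\psi^n((1+X)^{-b}\beta(u^-(c)v))=\beta(ht^{-n}u^-(c')v')=\beta(hu^-(p^nc')t^{-n}v').
\end{equation}

Let $\Lambda$ be a $K$-stable lattice and let $m \geq 1$ be as in (3) of lemma \ref{contract}. If $v \in V_0 \cap \Lambda$ and $c \in p^m\Zp$, then \eqref{local} is equal to $\beta(ht^{-n}(u^-(c')-1)v')$, which tends to $0$ uniformly in $b$. Lemma \ref{vanish} gives $u^-(c)v \in V_0$. Hence $V_0 \cap \Lambda$ is stable under $N_m^-$, and therefore under $K_m=1+p^m\mathrm{M}_2(\Zp)$.

Next, let $\Lambda' \subset \Lambda$ be a $K$-stable lattice such that $t^{-m}\Lambda' \subset \Lambda$. If $v \in V_0 \cap \Lambda'$ and $c \in p\Zp$, then $t^{-m}v' \in V_0 \cap \Lambda$, so \eqref{local} vanishes for $n=m$ and all $b$. By \eqref{expand}, we get $N_1^-(V_0 \cap \Lambda') \subset V_0$.

Finally, take any $v \in V_0$ and $g \in N_1^-$, and choose $\Lambda$ containing $v$. If $i \gg 0$, then $g^{-1}u(p^i)g$ belongs to $K_m$, and $y=(g^{-1}u(p^i)g-1)v$ belongs to $V_0 \cap \Lambda'$. Hence $\phi^i(X)\beta(gv)=\beta(gy)=0$, so that $\beta(gv)=0$.
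\end{proof}

\begin{theo}\label{frob}
If $V$ is a representation of $G$, then $j \mapsto \Res_{\Zp} \circ j$ is a bijection from the set of $G$-maps $V \to \Sigma(D)$ to the set of $\psi$-maps $V \to D$.
\end{theo}

\begin{proof}
An element $z$ of $\Sigma(D)$ is determined by the $\Res_{\Zp}(gz)$ for $g \in G$, which gives injectivity. Let $\beta$ be a $\psi$-map, and define a continuous linear map by $j(v)=\beta(v)+w\phi\psi(\beta(wv))$. It is enough to prove that $\Res_{\Zp}(gj(v))=\beta(gv)$ for all $g \in G$, since this forces $j$ to be equivariant.

Consider the $\psi$-map $\beta'(v,z)=\beta(v)-\Res_{\Zp}z$ on $V \oplus \Sigma(D)$. Call \emph{disc} a subset $g\Zp$ of $\PP(\Qp)$, and say that $y \in V \oplus \Sigma(D)$ \emph{vanishes on} $g\Zp$ if $\beta'(g^{-1}y)=0$. The stabilizer of $\Zp$ in $G$ is $ZP_0N_1^-$, so by proposition \ref{kernel} this depends only on the disc. By \eqref{expand}, $y$ vanishes on $g\Zp$ if and only if it vanishes on the $p$ discs $g(i+p\Zp)$.

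By construction, $y=(v,j(v))$ vanishes on $\Zp$ and on its complement $wt\Zp$. Hence it vanishes on all the discs obtained from these two by repeated subdivision. Any disc, once subdivided often enough, breaks up into discs of this kind. Therefore $y$ vanishes on every disc, as required.
\end{proof}

\begin{coro}\label{full}
If $V$ is an open subrepresentation of $\Sigma(D')$, then every $G$-map $V \to \Sigma(D)$ is induced by a unique morphism $D' \to D$. In particular, $\Sigma$ is fully faithful.
\end{coro}

\begin{proof}
By lemma \ref{extend}, the corresponding $\psi$-map extends to a $\psi$-map $\beta : \Sigma(D') \to D$. Let $M \subset D'$ be as in lemma \ref{vanish} and let $\Lambda$ be a $K$-stable lattice of $\Sigma(D')$ with $\Lambda \cap D' \subset M$. Suppose that $z \in \Lambda$ and $\Res_{\Zp}z=0$. For $b \in \Zp$, the element $x_b=wu(-b)z$ is supported in $p\Zp$ and hence lies in $M$. Therefore $t^{-n}u(-b)z=\delta(p)^{-n}w\phi^n(x_b)$ tends to $0$ uniformly in $b$, and lemma \ref{vanish} gives $\beta(z)=0$.

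Any $z \in \ker\Res_{\Zp}$ is sent into $\Lambda \cap \ker\Res_{\Zp}$ by a power of $X$, so $\beta=\alpha \circ \Res_{\Zp}$ for a map $\alpha : D' \to D$. This map is $A\dpar{X}$-linear and commutes with $\Gamma$ and $\psi$, hence with $\phi$ by \eqref{expand}. It induces the given map by theorem \ref{frob}, and it is unique because it is determined on a lattice of $D'$.
\end{proof}

\section{Construction of $(\phi,\Gamma)$-modules}\label{constr}

In this section, we produce $\psi$-maps. The only obstruction comes from the principal series of contracting characters, which we define first.

If $\chi$ is a contracting character, let $I(\chi)=I_\delta(\chi)$ be the space of continuous functions $f : G \to E_\chi$ such that
\[ f\left(\smat{a&b\\0&d}g\right)=\delta(d)\chi(d/a)f(g). \]
It is a Banach space for $\|f\|=\sup_K|f|$, on which $G$ acts by right translations. It is not locally compact. Note that $E_\chi$ has no non-trivial closed $E$-subspace stable under the values of $\chi$.

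\begin{lemm}\label{eval}
If there is a non-zero $G$-map $Y \to I(\chi)$, then $Y$ is not compact, and there is a continuous $[\Qp^\times]$-equivariant injection $E_\chi^* \to (Y^*)^N$.
\end{lemm}

\begin{proof}
Evaluation at $1$ gives a non-zero $N$-invariant map $Y \to E_\chi$, under which $[a]$ acts by $\chi(a)^{-1}$. Its image is therefore dense, and both assertions follow.
\end{proof}

Let $Y$ be a compactly generated representation of $G$, and let $\Lambda$ be a $K$-stable lattice that generates it. Since $G=PZK$, the lattice $\Lambda$ generates $Y$ under $P$. Put
\[ U=\sum_{n \geq 0}t^{-n}\Lambda, \qquad U_\infty=\bigcap_{n \geq 0}t^{-n}U. \]
The modules $t^{-n}U$ are open, decrease with $n$, and are stable under $N_{-n}\Gamma$. Hence $U_\infty$ is closed and stable under $P$. The quotient $U/t^{-1}U$ is finite, since $U=\Lambda+t^{-1}U$.

\begin{lemm}\label{obstr}
If $Y \neq t^{-1}U+Y(N)$, then there is a non-zero $G$-map $Y \to I(\chi)$ for some contracting character $\chi$.
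\end{lemm}

\begin{proof}
Let $U'$ be the image of $U$ in $Q=Y/Y(N)$, so that $Q=\cup_nt^nU'$. The hypothesis implies that $U' \neq t^{-1}U'$. Hence $\widehat{Q}=\varprojlim_nQ/t^{-n}U'$ is a non-zero finitely generated $A\dpar{t^{-1}}$-module, with a continuous linear action of $\Gamma$. The $A\dpar{t^{-1}}$-algebra of operators generated by $\Gamma$ is finite and commutative. A simple quotient of $\widehat{Q}$ for this algebra is a finite extension $E_\chi$ of $E\dpar{t^{-1}}$, on which $[a]$ acts by $\chi(a)^{-1}$ for a contracting character $\chi$. The resulting map $\lambda : Y \to E_\chi$ is continuous and has dense image, and we take $y \mapsto (g \mapsto \lambda(gy))$.
\end{proof}

\begin{prop}\label{smoothpart}
Let $\overline{Y}=Y/U_\infty$ and $\Pi=\overline{Y}(N)$.
\begin{enumerate}
\item Each compact subgroup of $N$ fixes an open submodule of $\overline{Y}$, and $P$ acts smoothly on $\Pi$.
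\item If $Y=t^{-1}U+Y(N)$, then $\Pi$ is finitely generated over $A[P]$ and $\Pi(N)=\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
We denote images in $\overline{Y}$ by a bar. By (2) of lemma \ref{contract}, there exists $m$ such that $(u-1)\Lambda \subset \cap_{n \geq 0}t^{-n}\Lambda \subset U_\infty$ for $u \in N_m$. Hence $N_m$ fixes $\overline{\Lambda}$. It then fixes $\overline{U}$, and $N_{m-n}$ fixes $t^{-n}\overline{U}$. Since $\overline{\Lambda}$ generates $\overline{Y}$ under $P$, every $y \in \overline{Y}$ is also fixed by an open subgroup of $N$. If $b \in \Qp$ and if $a$ is close enough to $1$, then $[a]y-y$ is fixed by $u(b\Zp)$ and $y$ is fixed by $u((a-1)b)$, so that
\[ [a](u(b)-1)y=(u(ab)-1)[a]y=(u(ab)-1)y=(u(b)-1)y. \]
This proves (1).

Under the hypothesis of (2), the finiteness of $U/t^{-1}U$ gives a finitely generated $A[P]$-submodule $\Pi'$ of $\Pi$ such that $\overline{U} \subset \Pi'+t^{-1}\overline{U}$. By induction, $\overline{U} \subset \Pi'+t^{-n}\overline{U}$ for all $n$. Any $u \in N$ fixes $t^{-n}\overline{U}$ for $n \gg 0$, so $(u-1)\overline{U} \subset \Pi'(N)$. As $\overline{U}$ generates $\overline{Y}$ and $N$ is normal in $P$, we get $\Pi \subset \Pi'(N) \subset \Pi' \subset \Pi$.
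\end{proof}

The next lemma is a form of Emerton's finiteness criterion (proposition 3.5 of \cite{Em}), combined with the construction of \S IV of \cite{Cgl}. We include a direct proof.

\begin{lemm}\label{finite}
Let $\Pi$ be a smooth representation of $P$ such that $\Pi(N)=\Pi$, generated by a finite $P_0$-stable submodule $W$, and let $\Pi^+=A[P^+]W$. The module $M=(\Pi^+)^*$ is finitely generated over $A\dcroc{X}$, and $D=M[1/X]$ is a $(\phi,\Gamma)$-module for which $\Pi^* \to M \to D$ is a $\psi$-map.
\end{lemm}

\begin{proof}
Let $\Pi_n=\sum_{i=0}^nA\dcroc{X}t^iW$, which is finite. The module $W$ is contained in a finite sum of modules $(u(b)-1)gW$ with $g \in P$. Applying $t^i$, we find $n_0$ and $e \geq 0$ such that $t^iW \subset X\Pi_{i+e}$ for all $i \geq n_0$. Hence $\Pi_n/X\Pi_n$ is the sum of the images of the $t^iW$ with $i<n_0$ or $n-e<i \leq n$, and has at most $|W|^{n_0+e}$ elements. The kernel of $X$ on $\Pi_n$ has the same cardinality. The kernel of $X$ on $\Pi^+$ is therefore finite, so $M/XM$ is finite and $M$ is finitely generated by Nakayama's lemma.

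Let $\psi : M \to M$ be the transpose of $t$. It commutes with $\Gamma$ and satisfies $\psi(\phi(f)x)=f\psi(x)$ for $f \in A\dcroc{X}$, so it extends to $D$. The kernel of the map
\[ \theta : M \to M^p, \qquad x \mapsto (\psi((1+X)^{-i}x))_{0 \leq i \leq p-1}, \]
is dual to $\Pi^+/\sum_iu(i)t\Pi^+$, which is a quotient of $W$. Hence $\theta : D \to D^p$ is injective. It is linear if $A\dpar{X}$ acts on the source through $\phi$, and both sides then have the same length, so it is bijective. We put $\phi(x)=\theta^{-1}(x,0,\hdots,0)$. This is the unique $y$ such that $\psi(y)=x$ and $\psi((1+X)^by)=0$ for all $b \in \Zp^\times$, so $\phi$ is semilinear and commutes with $\Gamma$. The bijectivity of $\theta$ now says that $D$ is a $(\phi,\Gamma)$-module with the given operator $\psi$.
\end{proof}

\begin{theo}\label{main}
If $V$ is a representation of $G$ such that $V^*$ is compactly generated, then at least one of the following holds.
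\begin{enumerate}
\item There is a non-zero $G$-map $V^* \to I_{\delta^{-1}}(\chi)$ for some contracting character $\chi$.
\item There is a $(\phi,\Gamma)$-module $D$ and an open $G$-map $j : V \to \Sigma(D)$ such that $(\ker j)^{G'}$ is open in $\ker j$. In particular, $\ker j$ is discrete if $V^{G'}$ is finite.
\end{enumerate}
\end{theo}

\begin{proof}
We apply the above to $Y=V^*$. By lemma \ref{obstr}, we can assume that $Y=t^{-1}U+Y(N)$. Proposition \ref{smoothpart} and lemma \ref{finite} then provide $\Pi$, which we endow with the discrete topology, as well as $M$ and $D$. Since $\Pi=\cup_nt^{-n}\Pi^+$, the map $\lambda \mapsto ((t^n\lambda)|_{\Pi^+})_{n \geq 0}$ identifies $\Pi^*$ with $\varprojlim_\psi M$.

Let $V'=U_\infty^\perp=\overline{Y}^*$. The composite $V' \to \Pi^* \to D$ is a $\psi$-map $\beta$. If $\Lambda_1$ is an $N_0$-stable lattice of $V$ and $b \gg 0$, then $t^nX^b\Lambda_1 \subset \Lambda^\perp$ for all $n \geq 0$ by lemma \ref{contract}, so that $X^b\Lambda_1 \subset U^\perp \subset V'$. By lemma \ref{extend} and theorem \ref{frob}, $\beta$ extends to $V$ and gives a $G$-map $j : V \to \Sigma(D)$.

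Let us study $\ker j$. The elements of $\Pi^*$ all of whose $P$-translates map to $0$ in $D$ form a $P$-stable submodule of $\varprojlim_\psi \ker(M \to D)$, which is finite because $\ker(M \to D)$ is. They are therefore fixed by $N$, and so they are zero since $\Pi(N)=\Pi$. Hence every $v \in V' \cap \ker j$ vanishes on $\Pi$, which means that $v \in V^N$. It follows that a $K$-stable lattice $\Lambda_1$ of $\ker j$ is killed by a power of $X$, and is hence fixed by $N_m$ and $N_m^-$ for some $m$. The lattice $t^{-m-1}\Lambda_1 \cap t^m\Lambda_1$ is then fixed by $N_{-1}$ and $N_0^-$, which generate $G'$.

It remains to show that $j$ is open. By proposition \ref{smoothpart}, $\overline{Y}^{N_0}$ is open, so its orthogonal $C \subset V'$ is a compact $A\dcroc{X}$-module. By lemma \ref{contract}, the image of $M$ in $D$ contains a lattice $M'$ that is stable under $\phi$. If $x \in M'$, then by compactness the sequence $(\phi^n(x))_{n \geq 0}$ lifts to some $\lambda \in \varprojlim_\psi M=\Pi^*$. The linear form $v=\lambda \circ (u(-1)-1)$ is defined on all of $\overline{Y}$ and kills $\overline{Y}^{N_0}$, so it belongs to $C$. Its restriction to $\Pi$ is $X\lambda$, and hence
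\[ \Res_{\Zp}(t^nj(v))=\beta(t^nv)=\phi^n(Xx)=\Res_{\Zp}(t^nXx) \quad \text{for all $n \geq 0$}. \]
By lemma \ref{basic}, $j(v)-Xx$ is fixed by $N$, so that $j(Xv)=X^2x$. The image of the compact module $C+wC$ thus contains the lattice $X^2M'+wX^2M'$. Every lattice of $V$ meets $C+wC$ in a closed submodule of finite index, and therefore has an open image.
\end{proof}

\begin{coro}\label{subreps}
If $V$ is a subrepresentation of $\Sigma(D)$, then there are sub-$(\phi,\Gamma)$-modules $D_2 \subset D_1 \subset D$ such that $\Sigma(D_2) \subset V \subset \Sigma(D_1)$ and $V/\Sigma(D_2)$ is a lattice of $\Sigma(D_1/D_2)$. Moreover, every $G$-map $V \to I(\chi)$ is zero.
\end{coro}

\begin{proof}
By lemma \ref{basic}, $V^*$ is compactly generated, $V^N$ is finite and $V$ has no non-zero smooth vector. Lemma \ref{eval} rules out (1) in theorem \ref{main}, so $V$ is isomorphic to an open subrepresentation of some $\Sigma(D_1)$. By corollary \ref{full}, the inclusion of $V$ in $\Sigma(D)$ comes from a morphism $\alpha : D_1 \to D$. As $\Sigma(\ker\alpha)$ meets $V$ trivially, it is discrete, and so $\alpha$ is injective.

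Apply this to the compact subrepresentation $V^\perp$ of $\Sigma(D_1)^*$. We find that $V^\perp$ is a lattice of $\Sigma(D_1/D_2)^*$ for some $D_2$, which is the first assertion. By lemmas \ref{eval} and \ref{basic}, a $G$-map $V \to I(\chi)$ is zero on $\Sigma(D_2)$. It then factors through a compact representation, and is zero by lemma \ref{eval}.
\end{proof}

\section{The complementary series}\label{compl}

In this section, we study the locally compact representations that inject in $I(\chi)$. We show that they are never admissible, and that irreducible ones exist for every $\chi$.

Let $s=\chi(p)$, and put $\chi(0)=0$. An element $f$ of $I(\chi)$ is determined by the function $f[x]=f(wu(-x))=f(u^-(-x)w)$ on $\Qp$, and we have
\[ (u(b)f)[x]=f[x-b], \qquad ([a]f)[x]=\delta(a)\chi(a)f[x/a]. \]
Let $e(x)=\delta(x)\chi(x)^2$, with $e(0)=0$, and let $f_\infty(g)=e(c)\chi(-\det g)^{-1}$ for $g=\smat{a&b\\c&d}$. We have $f_\infty \in I(\chi)$ and $f_\infty[x]=1$, so that $I(\chi)^N=E_\chi f_\infty$. Since $f_\infty(1)=0$, we have $I(\chi)^{G'}=0$.

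\begin{lemm}\label{holder}
There is a constant $C_0$ such that $|e(x)-e(y)| \leq C_0|\chi(x-y)|^2$ for all $x,y \in \Qp$. For each $f \in E_\chi[G]f_\infty$, there is a constant $C$ such that
\begin{equation}\label{two}
|f(u^-(c)k)-f(k)| \leq C|\chi(c)|^2 \quad \text{for all $k \in K$ and $c \in \Zp$}.
\end{equation}
\end{lemm}

\begin{proof}
By homogeneity and symmetry, we can assume that $x=1$ and $y \in \Zp$, and it is then enough to treat $y$ close to $1$. If $y \in 1+p^n\Zp$ with $n \geq 2$, then $y=z^{p^{n-2}}$ with $z \in 1+p^2\Zp$, and $e(y)-1=(e(z)-1)^{p^{n-2}}$. Since $e(z)$ is a principal unit, this is $O(|s|^{2n})$. For \eqref{two}, note that multiplying $kg$ on the left by $u^-(c)$ preserves the determinant, and changes the lower left entry by a bounded multiple of $c$.
\end{proof}

\begin{lemm}\label{dicho}
Let $V \neq 0$ be a representation with an injective $G$-map to $I(\chi)$, by which we view $V$ as a subset of $I(\chi)$. At least one of the following holds.
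\begin{enumerate}
\item The map $V^N \to E_\chi f_\infty$ is a topological isomorphism.
\item There is a discrete subrepresentation $V'$ of $V$, and $f \neq 0$, such that $s^nf \in V'$ for all $n \geq 0$.
\end{enumerate}
\end{lemm}

\begin{proof}
By lemma \ref{eval}, $V$ has no non-zero compact subrepresentation, so $V^*$ is compactly generated and theorem \ref{main} applies. In case (1) of that theorem, lemma \ref{eval} gives continuous equivariant injections $E_{\chi'}^* \to V^N \to E_\chi f_\infty$ for some $\chi'$. The composite is a linear map of finite dimensional $E\dpar{t}$-vector spaces. Its image is closed, non-zero and stable under the values of $\chi$. It is therefore an isomorphism, which gives (1).

In case (2) of theorem \ref{main}, $V'=\ker j$ is discrete, and it is non-zero by corollary \ref{subreps}. A smooth vector fixed by $N$ is fixed by $G'$, so $V'(N) \neq 0$. A non-zero $f \in V'(N)$ is smooth and satisfies $f(1)=0$, so $x \mapsto f[x]$ is locally constant with compact support. After applying a power of $t$ and then a power of $X$, we can assume that it is a non-zero multiple of the characteristic function of $\Zp$. We then have $\sum_{i=0}^{p-1}u(i)tf=\delta(p)sf$, which gives (2).
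\end{proof}

\begin{prop}\label{nonadm}
If $V$ is admissible, then every $G$-map $V \to I(\chi)$ is zero.
\end{prop}

\begin{proof}
Otherwise, after passing to a quotient, we are in the situation of lemma \ref{dicho}. In case (2), the vectors $s^nf$ have the same open stabilizer, which contradicts the admissibility of $V'$.

In case (1), lemma \ref{contract} gives $b$ such that $f=X^bwf_\infty$ satisfies $t^nf \to 0$ in $V$. The $t^nf$ lie in a $K$-stable lattice, which is noetherian, so they all belong to the $A\dcroc{K}$-module generated by finitely many of them. For a fixed $C$, condition \eqref{two} defines a closed $K$-stable subspace of $I(\chi)$. Hence all the $t^nf$ satisfy \eqref{two} with the same $C$. For $x \in \Qp$ and $n \gg 0$, we get
\[ |s|^n \cdot |f[x]-f[0]|=|(t^nf)[p^nx]-(t^nf)[0]| \leq C|s|^{2n}|\chi(x)|^2. \]
Therefore $f[x]=f[0]$ for all $x$, so that $X^{b+1}wf_\infty=0$ and $wf_\infty$ is fixed by some $N_m$. This is absurd, since $(wf_\infty)[x]=\chi(-1)e(-x)$ vanishes at $x=0$ and nowhere else.
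\end{proof}

\begin{theo}\label{exist}
For every contracting character $\chi$, there is an irreducible locally compact representation of $G$ that injects continuously in $I(\chi)$.
\end{theo}

\begin{proof}
For $n \geq 1$, let $\Lambda_n$ be the set of $f \in I(\chi)$ such that $\|f\| \leq |s|^{-n}$ and
\[ |f(u^-(c)k)-f(k)| \leq |\chi(c)| \quad \text{for all $k \in K$ and $c \in p^n\Zp$}. \]
This is a $K$-stable module over the ring of integers of $E_\chi$, and it is compact by Ascoli's theorem. The module $\Lambda_1$ is open in $\Lambda_n$, since it contains every $f \in \Lambda_n$ with $\|f\| \leq |s|^n$. Hence $V_0=\cup_n\Lambda_n$ is a locally compact representation of $K$, with the $\Lambda_n$ as lattices.

Let us show that for $g \in G$ and $n \geq 1$, we have $g\Lambda_n \subset \Lambda_{n'}$ for some $n'$. For $k \in K$, write $kg=\smat{a&0\\0&d}u(x)k'$ with $k' \in K$ and with $(a,d,x)$ in a compact subset of $\Qp^\times \times \Qp^\times \times \Qp$ that does not depend on $k$. If $c$ is small, put $c'=ca/d$ and $c''=c'/(1+c'x)$. The identity $u^-(c')u(x)=\smat{(1+c'x)^{-1}&x\\0&1+c'x}u^-(c'')$ gives
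\[ f(u^-(c)kg)-f(kg)=\delta(d)\chi(d/a)\left(e(1+c'x)f(u^-(c'')k')-f(k')\right). \]
If $f \in \Lambda_n$, then by lemma \ref{holder} the last factor has absolute value at most $\max(|\chi(c')|,C_0|\chi(c'x)|^2|s|^{-n})$. This is $|\chi(c')|$ once $c$ is small enough, uniformly in $k$ and $f$. Since $\chi(d/a)\chi(c')=\chi(c)$, the claim follows, and $V_0$ is a representation of $G$.

By \eqref{two}, $V_0$ contains $E_\chi[G]f_\infty$. Let $V$ be the closure of this space in $V_0$, and apply lemma \ref{dicho} to a non-zero subrepresentation of $V$. Case (2) is impossible, because $s^nf \to 0$ in $V_0$ for every $f \in V_0$. The subrepresentation therefore contains $E_\chi f_\infty$, and is equal to $V$.
\end{proof}

\section{Representations of $\GL_2(\Qp)$}\label{proofs}

In this section, we prove the theorems of the introduction. We begin with a structure theorem for admissible representations without smooth vectors.

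\begin{lemm}\label{cocomp}
If $Y$ is admissible and compactly generated, and has no non-zero smooth vector, then $Y$ has a subrepresentation $\Sigma_Y$, isomorphic to some $\Sigma(D)$, such that $Y/\Sigma_Y$ is compact. Every subrepresentation of $Y$ isomorphic to some $\Sigma(D')$ is contained in $\Sigma_Y$.
\end{lemm}

\begin{proof}
By proposition \ref{nonadm}, we are in case (2) of theorem \ref{main} for $V=Y^*$, and the map $j$ is open with discrete kernel. By duality, $Y$ has a subrepresentation $\Sigma(D)/C$ with compact quotient, where $C$ is a compact subrepresentation of $\Sigma(D)$. By corollary \ref{subreps}, $C$ is a lattice of some $\Sigma(D_1) \subset \Sigma(D)$. As $\Sigma(D_1)/C$ is a discrete subrepresentation of $Y$, it is zero. Hence $\Sigma(D_1)$ is compact, so that $D_1=0$ and $C=0$.

A $G$-map $\Sigma(D') \to Y/\Sigma_Y$ is dual to a map from a discrete representation to $\Sigma(D')^*$, and is therefore zero by lemma \ref{basic}.
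\end{proof}

\begin{theo}\label{cg}
If $Y$ is admissible and has no non-zero smooth vector, then $Y$ is compactly generated. It is therefore an extension of a compact representation by some $\Sigma(D)$.
\end{theo}

\begin{proof}
Let $\Lambda$ be a $K$-stable lattice. The representation $Y$ is the filtered union of its compactly generated subrepresentations $Y'$ that contain $\Lambda$. By lemma \ref{cocomp}, $\Sigma_{Y'}$ increases with $Y'$. As $\Lambda$ is noetherian, we can choose $Y'$ such that $\Sigma_{Y'} \cap \Lambda$ is maximal.

If $Y'' \supset Y'$ is compactly generated, then $\Sigma_{Y'}$ is open in $\Sigma_{Y''}$. By corollary \ref{full}, the quotient is of the form $\Sigma(D)$. It is discrete, so it is zero. Hence $Y''/Y'$ is both compact and discrete, so it is finite and $G'$ acts trivially on it. It follows that $G'$ acts trivially on the admissible representation $Y/Y'$, which is therefore finite.
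\end{proof}

\begin{proof}[Proof of theorem B]
By lemma \ref{basic} and (3) of theorem \ref{sheaf}, the functor takes values in the given category. It is fully faithful by Fontaine's equivalence and corollary \ref{full}. If $V$ belongs to that category, then theorem \ref{cg} gives $\Sigma(D) \subset V$ with compact quotient. The dual of this quotient is a discrete subrepresentation of $V^*$, so it is zero and $V=\Sigma(D)$.
\end{proof}

\begin{proof}[Proof of theorem A]
Here $A=E$. The representation $V^*$ is irreducible, hence generated by any non-zero lattice, and $V^{G'}=0$ because $V$ is infinite. We apply theorem \ref{main}.

Suppose first that there is an open map $j : V \to \Sigma(D)$ with discrete kernel. If $j=0$, then $V$ is discrete, and it is admissible by theorem \ref{known}. Otherwise, $V$ is an open subrepresentation of $\Sigma(D)$, and it is admissible by lemma \ref{basic}. If $D/D'$ is an irreducible quotient of $D$, then $V \to \Sigma(D/D')$ is open, hence non-zero, hence injective. Thus $\Sigma(D')$ is discrete, so that $D'=0$ and $D$ is irreducible. By corollary \ref{subreps}, either $V$ is compact or $V=\Sigma(D)$. In the latter case, $D$ is unique by corollary \ref{full}.

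Otherwise, $V^*$ injects in some $I_{\delta^{-1}}(\chi')$. By proposition \ref{nonadm}, neither $V^*$ nor $V$ is admissible. The previous paragraph, applied to $V^*$, shows that case (2) of theorem \ref{main} fails for $V^*$. Hence $V$ injects in some $I_\delta(\chi)$.

This shows that one of the four cases holds. Representations of types (1), (2) and (3) are admissible by theorem \ref{known} and lemma \ref{basic}, and those of type (4) are not by proposition \ref{nonadm}, so the four cases are disjoint. In case (4), $V$ is irreducible and not discrete, so lemma \ref{dicho} shows that $V^N \simeq E_\chi$, with $[a]$ acting by $\delta(a)\chi(a)$. Hence $V$ determines $\chi$, and $V$ contains $E_\chi[G]f_\infty$ as a dense submodule. Finally, every $\chi$ occurs by theorem \ref{exist}.
\end{proof}

\begin{proof}[Proof of theorem A']
By corollary \ref{subreps}, the non-zero proper subrepresentations of $\Sigma_\delta(\rho)$ are exactly its $G$-stable lattices. If $(\rho,\delta)$ is compatible, then there is one by theorem \ref{known}.

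Conversely, let $\Lambda$ be a $G$-stable lattice. The smooth representation $\Lambda^*$ is admissible and finitely generated by lemma \ref{basic}. After a finite extension of $E$, it therefore has an absolutely irreducible quotient $\pi$. The dual $\pi^*$ is a non-zero subrepresentation of $\Lambda$, so it is a lattice of $\Sigma_\delta(\rho)$, and in particular it is infinite. By theorem \ref{known}, after a further extension of $E$, it is also a lattice of $\Sigma_\delta(\rho')$ for a compatible pair $(\rho',\delta)$. Corollary \ref{full} then gives $\rho \simeq \rho'$.
\end{proof}

\begin{rema}
If $\rho$ is irreducible but not absolutely irreducible, then it is absolutely irreducible over the finite field $E'=\mathrm{End}(\rho)$. A $G$-stable lattice over $E$ generates one over $E'$, so theorem A' applied over $E'$ also decides whether $\Sigma_\delta(\rho)$ is irreducible over $E$. This completes the list of the representations of type (3) in theorem A.
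\end{rema}

\begin{thebibliography}{Col10b}

\bibitem[BB10]{BB}
{\scshape L.~Berger {\normalfont \&} C.~Breuil} -- ``Sur quelques repr\'esentations potentiellement cristallines de $\mathrm{GL}_2(\mathbf{Q}_p)$'', \emph{Ast\'erisque} (2010), no.~330, p.~155--211.

\bibitem[BL94]{BL}
{\scshape L.~Barthel {\normalfont \&} R.~Livn\'e} -- ``Irreducible modular representations of $\mathrm{GL}_2$ of a local field'', \emph{Duke Math. J.} \textbf{75} (1994), no.~2, p.~261--292.

\bibitem[Bre03]{Br}
{\scshape C.~Breuil} -- ``Sur quelques repr\'esentations modulaires et $p$-adiques de $\mathrm{GL}_2(\mathbf{Q}_p)$. I'', \emph{Compositio Math.} \textbf{138} (2003), no.~2, p.~165--188.

\bibitem[BV14]{BV}
{\scshape L.~Berger {\normalfont \&} M.~Vienney} -- ``Irreducible modular representations of the Borel subgroup of $\mathrm{GL}_2(\mathbf{Q}_p)$'', in \emph{Automorphic forms and Galois representations, Vol.~1}, London Math. Soc. Lecture Note Ser., vol.~414, Cambridge Univ. Press, 2014; arXiv:1202.3609.

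\bibitem[CD14]{CD}
{\scshape P.~Colmez {\normalfont \&} G.~Dospinescu} -- ``Compl\'et\'es universels de repr\'esentations de $\mathrm{GL}_2(\mathbf{Q}_p)$'', \emph{Algebra Number Theory} \textbf{8} (2014), no.~6, p.~1447--1519.

\bibitem[CDP14]{CDP}
{\scshape P.~Colmez, G.~Dospinescu {\normalfont \&} V.~Pa\v{s}k\={u}nas} -- ``The $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbf{Q}_p)$'', \emph{Camb. J. Math.} \textbf{2} (2014), no.~1, p.~1--47.

\bibitem[Col10a]{Cmir}
{\scshape P.~Colmez} -- ``$(\varphi,\Gamma)$-modules et repr\'esentations du mirabolique de $\mathrm{GL}_2(\mathbf{Q}_p)$'', \emph{Ast\'erisque} (2010), no.~330, p.~61--153.

\bibitem[Col10b]{Cgl}
{\scshape P.~Colmez} -- ``Repr\'esentations de $\mathrm{GL}_2(\mathbf{Q}_p)$ et $(\varphi,\Gamma)$-modules'', \emph{Ast\'erisque} (2010), no.~330, p.~281--509.

\bibitem[DEG26]{DEG}
{\scshape A.~Dotto, M.~Emerton {\normalfont \&} T.~Gee} -- ``A categorical $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbf{Q}_p)$'', preprint, 2026, arXiv:2603.26887.

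\bibitem[Eme08]{Em}
{\scshape M.~Emerton} -- ``On a class of coherent rings, with applications to the smooth representation theory of $\mathrm{GL}_2(\mathbf{Q}_p)$ in characteristic $p$'', preprint, 2008.

\bibitem[Fon90]{Fo}
{\scshape J.-M. Fontaine} -- ``Repr\'esentations $p$-adiques des corps locaux. I'', in \emph{The Grothendieck Festschrift, Vol.~II}, Progr. Math., vol.~87, Birkh\"auser, 1990, p.~249--309.

\bibitem[Laz65]{La}
{\scshape M.~Lazard} -- ``Groupes analytiques $p$-adiques'', \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{26} (1965).

\bibitem[Pa\v{s}13]{Pa}
{\scshape V.~Pa\v{s}k\={u}nas} -- ``The image of Colmez's Montreal functor'', \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{118} (2013), p.~1--191.

\end{thebibliography}
\end{document}
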